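\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{tikz}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\Delta}
\newcommand{\tr}{\operatorname{tr}}
\title{Straight defect lines in the periodic patches of Abelian sandpiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Add $n$ grains at the origin of $\Z^2$ to a constant background $h\le2$
and stabilize. In pictures, each patch of the resulting sandpile is
periodic apart from a few straight lines. We prove that this remains true
as $n\to\infty$. In any closed disk inside a patch of the scaling limit,
the sandpile agrees exactly with translates of an Apollonian periodic
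pattern, except within a bounded distance of a tropical curve. The number
of edges of this curve is bounded independently of $n$. Thus the disk
contains order $n$ sites and only $O(\sqrt n)$ defects. The result applies
to infinitely many patches.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $h\le2$ be an integer. Start with $h$ grains on each site of $\Z^2$
and $n$ more at the origin. As long as some site holds four or more
grains, let it \emph{topple}, passing one grain to each neighbor. The
process stops. Neither the final configuration $\sigma_n$ nor the
\emph{odometer} $u_n$, which counts the topplings at each site, depends on
the order of the moves \cite{BTW,Dhar,FLP}.

Pictures of $\sigma_n$ show curvilinear regions of diameter comparable to
$\sqrt n$, each filled with a doubly periodic pattern. The periodicity is
broken along a few thin straight lines. Such patterns and lines were
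studied experimentally by Ostojic \cite{Ostojic}, by Dhar, Sadhu and
Chandra \cite{DSC}, and by Caracciolo, Paoletti and Sportiello \cite{CPS}.
A scaling limit cannot see any set of defects of vanishing density, so it
leaves open whether defects multiply as the pile grows. We ask whether the
pictures are right: is a patch exactly periodic away from a bounded number
of lines?

Pegden and Smart \cite{PS} proved for $h=0$ that $u_n(\sqrt n\,x)/n$
converges to a function $U$, locally uniformly away from the origin.
Bou-Rabee's theorem \cite[Theorem~9.2]{Bou} covers every $h\le2$. Away from
the origin the limiting density of grains is $h+\D U$. Levine, Pegden and
Smart \cite{Apollonian,LPS} described the equation for $U$ by means of the
\emph{band packing}. This is the union, over $k\in\Z$, of the Apollonian
packings generated by the lines $x_1=2k$ and $x_1=2k+2$ and the unit circle
about $(2k+1,0)$. A circle of this packing with center $(a,b)$ and radius
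$r$ gives the rational matrix
\begin{equation}\label{peak}
 P=\frac12\begin{pmatrix}r+a&b\\ b&r-a\end{pmatrix}
   +\begin{pmatrix}2-h&0\\0&0\end{pmatrix},
\end{equation}
which we call a \emph{peak} of radius $r$. For every peak they constructed
a function $o_P:\Z^2\to\Z$ that differs by a doubly periodic function from
a quadratic polynomial with Hessian $P$. The periodic configuration
$h+\D o_P$ is the \emph{pattern} of $P$. Its mean height is $2+r$. By a
\emph{patch} we mean a connected open subset of $\{U>0\}\setminus\{0\}$ on
which $U$ is a quadratic polynomial whose Hessian is a peak.

The closest earlier result is the stability theorem of Pegden and Smart
\cite[Theorem~10]{Pattern}. It implies that the pattern of $P$ is seen
around all but $o(n)$ sites of a patch. For a Dirichlet problem in a
square, where the limit is explicit, they obtained a polynomial saving, and
they posed the problem of proving that the defects are one-dimensional
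\cite[Theorem~1 and Open Problem~2]{Pattern}. Straight defects have been
established when the number of added grains is fixed. Kalinin and
Shkolnikov \cite{KS,Solitons} proved that finitely many grains added to the
constant state $3$ in a large convex domain produce a tropical curve.
Lupercio \cite{Lup} showed that a fixed addition to a periodic background,
if it does not explode, gives a state that is periodic on cones, apart from
finitely many strips and a finite set. In our setting that finite set is
the whole pile.

Our starting point is Kalinin's theorem \cite{Kalinin} that the limiting
boundary is straight where it meets the axes. He proves that
$U\ge\frac{3-h}2d^2$ in a half-disk, where $d$ is the distance to its
diameter. Hopf's lemma turns this into an equality, so these half-disks are
patches of density three. His proof uses integrality to forbid a small
positive curvature of $U-\frac{3-h}2d^2$. We use an obstruction of the same
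kind at an arbitrary peak, and keep track of the error for finite $n$.

A \emph{tropical curve} is the set where a minimum of finitely many affine
functions with rational slopes is not differentiable. It consists of
straight edges and cuts the plane into convex \emph{cells}.

\begin{theorem}\label{thm:main}
Fix an integer $h\le2$, a patch with Hessian $P$, and a closed disk $B$
inside this patch. There is a constant $C$ such that the following holds
for all large $n$.
\begin{enumerate}
\item[(a)] There is a quadratic polynomial $q_n$ with Hessian $P$ such that
$|u_n-q_n|\le C\sqrt n$ on $\sqrt n\,B$.
\item[(b)] There is a tropical curve $\mathcal T_n$ with at most $C$ edges
such that, in each of its cells, $\sigma_n$ coincides with a single
translate of the pattern of $P$ at all sites of $\sqrt n\,B$ whose distance
from $\mathcal T_n$ exceeds $C$. The directions of the edges belong to a
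finite set independent of $n$.
\end{enumerate}
In particular, only $O(\sqrt n)$ sites of $\sqrt n\,B$ are exceptional.
\end{theorem}

For example, in a patch of density three all but $O(\sqrt n)$ sites of
$\sqrt n\,B$ carry exactly three grains. The next statement is a by-product
of the proof. It shows that Theorem~\ref{thm:main} has many cases.

\begin{theorem}\label{thm:patches}
For every integer $h\le2$ there is $\rho_*>0$ with the following
properties. Suppose that $U$ is twice differentiable at $x\ne0$ and
$h+\tr D^2U(x)>2$. If $|x|<\rho_*$, or if $D^2U(x)$ has an eigenvalue at
most $-1$, then $x$ lies in a patch. Every annulus
$\{\rho_1<|x|<\rho_2\}$ with $0<\rho_1<\rho_2\le\rho_*$ meets a patch. In
particular there are infinitely many maximal patches.
\end{theorem}

One line crossing $\sqrt n\,B$ already produces order $\sqrt n$ defects,
but we do not prove that $\mathcal T_n$ must meet the disk. The constant
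$C$ depends on $B$, and we make no claim at the boundary of a patch. Nor do
we estimate how fast the affine part of $q_n$ converges after rescaling.

The main step is (a). Subtract from the odometer a polynomial with Hessian
$P$. The superlevel sets of the difference can escape through only three
exits, namely the source and two opposite sides of a large square. A
covering lemma gives, through each point of the graph over a small disk, a
plane that lies below paths to all three exits. By rotating a parabolic
cylinder we show that this plane lies below the graph over the whole small
disk, up to $O(\sqrt n)$. So the difference is almost convex. Integrality
forbids positive curvature, and hence it is almost affine. This use of
planar level sets is in the spirit of the classical arguments of Rad\'o and
Kneser for harmonic maps.

Inserting (a) into \cite[Theorem~10]{Pattern} would leave $O(n^{3/4})$
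defects. To obtain (b) we take an infimal convolution with a kernel that
has flat faces. The result is an exactly concave function with slopes in a
lattice, and (a) allows only boundedly many slopes.

\section{Comparison with quadratic polynomials}
Put $m=3-h\ge1$. On the lattice, $\D v(x)=\sum_{z\sim x}(v(z)-v(x))$, and
$\partial X$ is the set of sites outside $X$ that have a neighbor in $X$.
An \emph{integer affine} function is one of the form $p\cdot x+c$ with
$p\in\Z^2$ and $c\in\Z$.

\paragraph{Least action and the limit.}
Call $v:\Z^2\to\Z$ \emph{stable} at $x$ if $\D v(x)\le m$. Stability is
preserved by taking minima and by adding integer affine functions. The
least action principle \cite[Lemmas~2.3--2.4]{FLP} says that $u_n$ is the
smallest function $v:\Z^2\to\Z_{\ge0}$ with $n\delta_0+\D v\le m$. In
particular $u_n$ is stable everywhere. Off the origin
$\D u_n=\sigma_n-h$ is bounded uniformly in $n$.

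Cut each lattice square along a diagonal, extend $u_n$ affinely to the
triangles, and put $U_n(x)=u_n(\sqrt n\,x)/n$. By \cite[Theorem~1.1]{FLP}
there is $R>1$ such that every $U_n$ vanishes outside $B_{R-1}(0)$. As
recalled above, $U_n\to U$ locally uniformly away from $0$. The
distribution $\D U+\delta_0$ is a bounded function. Hence
$U+\frac1{2\pi}\log|x|$ belongs to $W^{2,p}_{\rm loc}$ for all $p<\infty$,
so it is $C^1$ and twice differentiable almost everywhere. We set
$U(0)=+\infty$. The minimum principle for the superharmonic function
$u_n-\frac m4|x|^2$, applied in a small disk about the source, shows that
\begin{equation}\label{uniform}
 \min(U_n,M)\to\min(U,M)\quad\text{uniformly on $\R^2$, for every $M$.}
\end{equation}

\paragraph{The admissible Hessians.}
Let $\Gamma$ be the set of symmetric matrices $A$ for which some everywhere
stable function satisfies $v(x)=\frac12x^TAx+o(|x|^2)$. Levine, Pegden and
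Smart \cite[Theorem~1.1]{LPS} proved that $A\in\Gamma$ if and only if
$\tr A\le m-1$ or $A\preceq P$ for some peak $P$. They state this for
$m=1$, and adding $\frac{m-1}2x_1(x_1+1)$ gives the general case. The set
$\Gamma$ is closed, and it is downward closed for the semidefinite order.

Formula \eqref{peak} identifies the symmetric matrices of trace at least
$m-1$ with closed disks, and the semidefinite order with inclusion. The
open disks of the band packing are disjoint and have dense union. This
gives the following description of $\partial\Gamma$. It contains every
matrix
\begin{equation}\label{cone}
 P-t\,\nu\nu^T,\qquad P\text{ a peak of radius }r,\quad |\nu|=1,\quad 0\le t\le r .
\end{equation}
Every element of $\partial\Gamma$ with trace greater than $m-1$ has this
form with $t<r$. All the other elements have trace $m-1$, and they form a
nowhere dense subset of the plane $\{\tr A=m-1\}$.

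\paragraph{Two comparison principles.}
The next lemma is a quantitative version of the construction by translated
copies in \cite[Lemma~4.1]{PS}. Put $\eta_n=33R/\sqrt n$. We allow
$n=\infty$, with $U_\infty=U$ and $\eta_\infty=0$.

\begin{lemma}\label{lem:compare}
Let $W\subset B_{2R}(0)$ be open and let $Q$ be a quadratic polynomial with
Hessian $A$, where $\|A\|\le\sqrt n$.
\begin{enumerate}
\item[(i)] If $A$ is not in the interior of $\Gamma$ and $U_n\ge Q$ on
$\partial W$, then $U_n\ge Q-\eta_n$ in $W$.
\item[(ii)] If $A\in\Gamma$, $0\notin W$, $Q\ge0$ in $W$, and $U_n\le Q$ on
$\partial W$, then $U_n\le Q+\eta_n$ in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{uniform} it suffices to treat finite $n$. Put
$q(x)=nQ(x/\sqrt n)$, $W'=\sqrt n\,W$ and $L=2R\sqrt n+1$. Let $\phi$ be
the piecewise affine interpolation of the lattice values of $u_n-q$. It
differs from $u_n-q$ by at most $\|A\|\le L$. Since $11L\le n\eta_n$, we
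need to prove $\phi\ge-10L$ in $W'$ for (i), and $\phi\le10L$ in $W'$ for
(ii).

For (i) let $X$ be the set of sites of $W'$ where $\phi<-L$. We have
$\phi\ge-L$ on $\partial W'$, and $\phi$ is affine on edges, so
$\phi\ge-L$ on $\partial X$. If $\phi(z)<-L$ at some $z\in W'$, then $\phi$
does not increase on the segment from $z$ to the lowest vertex of its
triangle, and that vertex lies in $X$. So it is enough to bound $\phi$ on
$X$. The same reduction applies to (ii), with $X$ the set of sites of $W'$
where $\phi>L$. In both cases $|x|\le L$ on $X\cup\partial X$.

We use the following copies. Let $v$ be stable everywhere, let $q'$ be a
quadratic polynomial, and put $w=v-q'$. Fix a site $a$. For each site $c$
the function $q'(x)-q'(x-c+a)$ is affine. Round its slope and its value at
$c$ to the nearest integers, and add the result to $v(x-c+a)$. This gives
an everywhere stable function $v_c$ with
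\begin{equation}\label{copy}
 |v_c(x)-q'(x)-w(x-c+a)|\le|x-c|+1 .
\end{equation}

To prove (i), suppose $\phi(a)<-10L$ for some $a\in X$. Take $v=u_n$ and
$q'=q+|x-a|^2/L$. Then $w(a)<-10L$, while $w\ge-5L$ on $\partial X$. For
every $x\in\Z^2$ define
\[
 v^*(x)=\min\{v_c(x):\ x-c+a\in X\cup\partial X\}.
\]
By \eqref{copy}, the choice $c=x$ gives a value below $q'(x)-9L$, and every
choice with $x-c+a\in\partial X$ gives at least $q'(x)-8L$. So the minimum
is attained with $x-c+a\in X$. The same $c$ is then allowed at the four
neighbors of $x$, and $\D v^*(x)\le\D v_c(x)\le m$. Since $v^*-q'$ is
bounded, $A+\frac2LI\in\Gamma$. Hence $A$ is interior to $\Gamma$, a
contradiction.

To prove (ii), take an everywhere stable $v=q+o(|x|^2)$ and put
$q'=q-|x|^2/L$. Then $w$ attains its minimum at some site $a$. Adding an
integer to $v$, we may assume $0\le w(a)<1$. By \eqref{copy} the stable
function
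\[
 v^*=\lceil5L\rceil+\min_{c\in X\cup\partial X}v_c
\]
satisfies $q+L\le v^*\le q+10L$ on $X\cup\partial X$. In particular
$v^*\ge0$ on $X$ and $v^*\ge u_n$ on $\partial X$. Since $0\notin X$,
replacing $u_n$ by $\min(u_n,v^*)$ on $X$ gives a competitor for least
action. Therefore $u_n\le v^*\le q+10L$ on $X$.
\end{proof}

Applying the case $n=\infty$ to small disks, we recover the sandpile
equation: $D^2U(x)\in\partial\Gamma$ at every $x\ne0$ where $U$ is positive
and twice differentiable.

\section{The odometer near a point of density above two}\label{sec:local}
Throughout this section $x_0\ne0$ is a point where $U$ is positive and
twice differentiable, and where the density exceeds two. By \eqref{cone},
\[
 D^2U(x_0)=P-t\,\nu_0\nu_0^T
\]
for a peak $P$ of radius $r$, a unit vector $\nu_0$, and some $0\le t<r$.
Our aim is the following estimate.

\begin{lemma}\label{lem:local}
If $P$ is not positive definite, there are a disk about $x_0$ and
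polynomials $Q_n$ with Hessian $P$ such that $|U_n-Q_n|\le9\eta_n$ in this
disk for all large $n$. Consequently $t=0$ and $x_0$ lies in a patch.
\end{lemma}

\paragraph{Test functions.}
Fix numbers $\tau$ and $\kappa$ with $t<\tau<\kappa\le r$. Let $Q_0$ be the
polynomial with Hessian $P$ that has the same value and gradient as $U$ at
$x_0$. Put $F_n=U_n-Q_0$ and $F=U-Q_0$. Choose $\rho_0>0$ so that the
closure of $B_{2\rho_0}(x_0)$ lies in $\{U>0\}\setminus\{0\}$ and
\begin{equation}\label{flat}
 |F(x)|\le\frac\tau2|x-x_0|^2\qquad(|x-x_0|\le2\rho_0).
\end{equation}
A \emph{test function} is an affine function, or an affine function minus
$\frac\kappa2(\nu\cdot x)^2$ for a unit vector $\nu$. If $\varphi$ is a test
function, the Hessian of $Q_0+\varphi$ lies in $\partial\Gamma$. Let $D$ be
a closed square of side $2R$ centered at the origin. Its orientation will
be chosen later. All paths below lie in $D$. For large $n$, and for
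$n=\infty$, every test function has the following two properties.
\begin{enumerate}
\item[(A)] If $z\in D$ and $F_n(z)>\varphi(z)+\eta_n$, then a path in
$\{F_n>\varphi\}$ joins $z$ to the origin or to a point where
$Q_0+\varphi<0$.
\item[(B)] If $F_n(z)<\varphi(z)-\eta_n$, then every closed path in
$\{F_n\ge\varphi\}$ has winding number zero about $z$.
\end{enumerate}
For (A), let $W$ be the component of $z$ in $D\cap\{F_n>\varphi\}$. If
$Q_0+\varphi\ge0$ on $W$, then $U_n>0$ there, so $W\subset B_{R-1}(0)$ and
$F_n=\varphi$ on $\partial W$. Lemma~\ref{lem:compare}(ii) then forces
$0\in W$. For (B), a nonzero winding number would put $z$ in a bounded
component of the complement of the path, contrary to
Lemma~\ref{lem:compare}(i).

\paragraph{Opposite directions are separated.}
For a unit vector $\nu$ put
$\varphi_\nu(x)=-\frac\kappa2(\nu\cdot(x-x_0))^2$. By \eqref{flat} we have
$F>\varphi_\nu$ on the segment $\{x_0+s\nu:|s|\le\rho_0\}$, except at $x_0$,
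where equality holds. We claim that
\begin{equation}\label{separate}
 \text{no path in $\{F>\varphi_\nu\}$ joins the two halves of this segment.}
\end{equation}
Otherwise there is a simple polygonal such path that meets the segment only
at its two ends. Together with the part of the segment between these ends
it forms a simple polygon. For one of the unit vectors $\nu'\perp\nu$, the
points $x_0+s\nu'$ lie inside the polygon for all small $s>0$. The function
$F-\varphi_\nu$ has a positive lower bound on the path, and
$\nu'\cdot(x-x_0)$ vanishes on the segment. So for a small $c>0$,
\[
 F(x)\ge\varphi_\nu(x)+c\,\nu'\cdot(x-x_0)
\]
on the whole polygon. Property (B) gives $F(x_0+s\nu')\ge cs$ for small
$s>0$, which contradicts \eqref{flat}.

Now fix $\theta$ with
\begin{equation}\label{theta}
 0<\theta<\tfrac12(\kappa-\tau)\rho_0
\end{equation}
and put $\rho=\theta/\kappa<\rho_0$. The tangent plane to $\varphi_\nu$ at
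$x_0+\rho\nu$ is
\[
 \lambda_\nu(x)=\tfrac12\theta\rho-\theta\,\nu\cdot(x-x_0).
\]
Thus $F>\lambda_\nu$ at $x_0+\rho\nu$. Both $\lambda_\nu$ and
$\lambda_{-\nu}$ lie above $\varphi_\nu$.

\paragraph{Three exits.}
Assume from here to the end of the proof of Lemma~\ref{lem:local} that $P$
is not positive definite. Choose a unit vector $e$ with $e^TPe\le0$, and
give $D$ sides parallel and perpendicular to $e$. The \emph{exits} are
\[
 T_0=\{0\},\qquad T_1=D\cap\{x\cdot e=R\},\qquad T_2=D\cap\{x\cdot e=-R\}.
\]
For any test function $\varphi$, the polynomial $Q_0+\varphi$ is concave in
the direction $e$. Its Laplacian is at least $m-1\ge0$, so it is convex in
the perpendicular direction. From a point where $Q_0+\varphi<0$ we can
therefore move along $e$ or $-e$ to an exit without increasing
$Q_0+\varphi$. This move stays in $\{F_n>\varphi\}$ because $U_n\ge0$. On
$T_1$ and $T_2$ we have $U_n=0$, so there $\{F_n>\varphi\}$ is a sublevel
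set of a convex function. We obtain two more properties.
\begin{enumerate}
\item[(C)] If $z\in D$ and $F_n(z)>\varphi(z)+\eta_n$, then a path in
$\{F_n>\varphi\}$ joins $z$ to an exit.
\item[(D)] Each set $T_i\cap\{F_n>\varphi\}$ is connected.
\end{enumerate}

Let $E_i$ be the set of unit vectors $\nu$ for which a path in
$\{F>\lambda_\nu\}$ joins $x_0+\rho\nu$ to $T_i$. These three sets are open,
and they cover the circle by (C). No $E_i$ contains both $\nu$ and $-\nu$.
Indeed, the two paths would lie in $\{F>\varphi_\nu\}$, and (D) would join
their ends, contrary to \eqref{separate}.

\begin{figure}[htbp]
 \centering
 \begin{tikzpicture}[x=1cm,y=1cm,>=stealth,font=\small]
  \fill[black!5] (0,0) circle (1.8);
  \draw[gray] (-2.2,-2.2) rectangle (2.2,2.2);
  \draw[very thick] (-2.2,2.2) -- (2.2,2.2) node[right] {$T_1$};
  \draw[very thick] (-2.2,-2.2) -- (2.2,-2.2) node[right] {$T_2$};
  \draw[thick] (1,.25) .. controls (.7,.3) and (.35,0) .. (0,0);
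  \draw[thick] (1,.25) .. controls (1.35,.8) and (1.05,1.5) .. (1.2,2.2);
  \draw[thick] (1,.25) .. controls (1.4,-.4) and (1.15,-1.4) .. (1.35,-2.2);
  \fill (0,0) circle (2pt) node[left] {$T_0$};
  \fill (1,.25) circle (1.7pt) node[right] {$y$};
  \draw[->] (-2.8,-.5) -- (-2.8,.5) node[above] {$e$};
  \node at (-1.85,1.85) {$D$};
 \end{tikzpicture}
 \caption{The three exits. The support of $U_n$ lies in the shaded disk. We
 look for one plane through $(y,F_n(y))$ that stays below the graph of
 $F_n$, up to $2\eta_n$, along paths to all three exits.}
 \label{fig:exits}
\end{figure}

\paragraph{A plane below three paths.}
We pass to finite $n$. For a point $y$ and a slope $p$ write
\[
 \ell_{y,p}(x)=F_n(y)+p\cdot(x-y).
\]
We claim that there is $\delta>0$ such that, for all large $n$, all
$y\in B_\delta(x_0)$ and all $\nu\in E_i$,
\begin{equation}\label{transfer}
 \text{a path in $\{F_n\ge\ell_{y,-\theta\nu}\}$ joins $y$ to $T_i$.}
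\end{equation}
We use the standard interior gradient estimate. If $\D v$ is bounded on a
lattice ball of radius $k$, then the differences of $v$ at its center are
$O(k+\max|v|/k)$. This follows from the difference estimates for the
potential kernel and for harmonic functions
\cite[Sections~4.4 and~6.3]{LL}. Apply it to $nF_n(\cdot/\sqrt n)$ with
$k=\delta_1\sqrt n$. By \eqref{flat} and \eqref{uniform}, the Lipschitz
constant of $F_n$ on $B_{2\delta_1}(x_0)$ is $O(\delta_1)$ for large $n$.
Fix $\delta_1<\rho$ so small that it is at most $\theta$, and take
$\delta\le\delta_1/10$.

Start from $y$ and go straight to $y+\delta_1\nu$. The Lipschitz bound gives
$F_n\ge\ell_{y,-\theta\nu}$ on this segment. Then go straight to
$x_0+\delta_1\nu$, continue to $x_0+\rho\nu$, and follow the path from the
definition of $E_i$. From $x_0+\delta_1\nu$ onward we have
\[
 F(x)+\theta\,\nu\cdot(x-x_0)\ge\tfrac12\theta\delta_1\ge5\theta\delta,
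\]
first by \eqref{flat} and then because $F>\lambda_\nu$. On the short
segment before that point the left side is at least $3\theta\delta$.
Replacing $x_0$ by $y$ costs at most $\theta\delta$, and
$F(y)\le\theta\delta$. So $F(x)-F(y)+\theta\,\nu\cdot(x-y)\ge\theta\delta$
along the path after its first segment. This margin does not depend on $y$
or $\nu$, and \eqref{uniform} with a large $M$ gives \eqref{transfer}.

We also need a planar form of the covering theorems of
Knaster--Kuratowski--Mazurkiewicz and Lusternik--Schnirelmann.

\begin{lemma}\label{lem:cover}
Suppose that three relatively open sets cover a closed disk, and that none
of them contains two antipodal boundary points. Then the three sets have a
common point.
\end{lemma}

\begin{proof}
Otherwise a partition of unity subordinate to the cover maps the disk into
the boundary of a triangle. Lift this map to the universal cover $\R$. A
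continuous real function on a circle takes equal values at some pair of
antipodal points. At these two points the same member of the partition is
positive, a contradiction.
\end{proof}

Fix a large $n$ and $y\in B_\delta(x_0)$. Let $O_i$ consist of the slopes
$|p|\le\theta$ for which a path in $\{F_n>\ell_{y,p}-2\eta_n\}$ joins $y$ to
$T_i$, with the extra requirement $-p/\theta\in E_i$ when $|p|=\theta$.
These sets are relatively open. They cover the open disk by (C) and its
boundary by \eqref{transfer}. None contains an antipodal pair on the
boundary. Lemma~\ref{lem:cover} gives a slope $p$ in all three. Write
$\ell_y=\ell_{y,p}$ for this slope. Then $\ell_y(y)=F_n(y)$,
$|\nabla\ell_y|\le\theta$, and
\begin{equation}\label{tripod}
 \text{paths in $\{F_n>\ell_y-2\eta_n\}$ join $y$ to all three exits,}
\end{equation}
as in Figure~\ref{fig:exits}.

\paragraph{Rotating a parabolic cylinder.}
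We next show that, after decreasing $\delta$, for all large $n$
\begin{equation}\label{convex}
 F_n(z)\ge\ell_y(z)-3\eta_n\qquad(y,z\in B_\delta(x_0)).
\end{equation}
For a unit vector $\nu$ consider the test function
\[
 \chi_\nu(x)=\ell_y(x)-2\eta_n-\frac\kappa2(\nu\cdot(x-z))^2 .
\]
At the two points $z\pm\rho_0\nu$, estimate \eqref{flat} gives
\[
 F_n-\chi_\nu\ge\frac{\kappa-\tau}2\rho_0^2-\theta\rho_0-O(\delta)-o(1),
\]
uniformly in $y$, $z$ and $\nu$. By \eqref{theta} this exceeds $\eta_n$ if
$\delta$ is small and $n$ is large. So (C) joins each of the two points to
an exit inside $\{F_n>\chi_\nu\}$. The paths in \eqref{tripod} also lie in
this set. By (D), there is a path in $\{F_n>\chi_\nu\}$ from $z+\rho_0\nu$
to $z-\rho_0\nu$.

Suppose that \eqref{convex} fails. Then $F_n(z)<\chi_\nu(z)-\eta_n$ for
every $\nu$, so such a path avoids $z$. Let $\alpha(\nu)$ be the angle it
sweeps about $z$. This is an odd multiple of $\pi$, and by (B) it does not
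depend on the choice of the path. It is locally constant in $\nu$, because
the same path, extended by two short arcs, serves for all nearby
directions. Hence $\alpha$ is constant on the circle. But
$\chi_{-\nu}=\chi_\nu$, and reversing the path gives
$\alpha(-\nu)=-\alpha(\nu)$. This contradiction proves \eqref{convex}.

\paragraph{From convex to affine, proof of Lemma~\ref{lem:local}.}
Put $\ell=\ell_{x_0}$. By \eqref{convex} we have $F_n\ge\ell-3\eta_n$ on
$B_\delta(x_0)$. Suppose that $F_n(y)>\ell(y)+9\eta_n$ for some
$y\in B_{\delta/2}(x_0)$. The affine function $\ell_y-\ell$ exceeds
$9\eta_n$ at $y$, and by \eqref{convex} it is at most $3\eta_n$ at $x_0$.
Take orthonormal coordinates $(\xi_1,\xi_2)$ centered at $x_0$, with its
gradient pointing in the positive $\xi_2$ direction. Then
$\ell_y\ge\ell+9\eta_n$ on the line $\xi_2=\delta/2$. In the square
$|\xi_1|,|\xi_2|\le\delta/2$ consider
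\[
 \varphi=\ell-3\eta_n+9\eta_n\Bigl(\frac12+\frac{\xi_2}\delta\Bigr)
          -\frac\kappa2\xi_1^2 .
\]
On the top side $\varphi\le\ell_y-3\eta_n$. On the other three sides
$\varphi\le\ell-3\eta_n$, as soon as $9\eta_n\le\kappa\delta^2/8$. Thus
$\varphi\le F_n$ on the boundary of the square by \eqref{convex}, and
Lemma~\ref{lem:compare}(i) gives
\[
 \ell(x_0)=F_n(x_0)\ge\varphi(x_0)-\eta_n=\ell(x_0)+\tfrac12\eta_n .
\]
This is impossible. So $|F_n-\ell|\le9\eta_n$ on $B_{\delta/2}(x_0)$, and we
take $Q_n=Q_0+\ell$. On this disk $F$ is a uniform limit of affine
functions, so it vanishes by \eqref{flat}. \hfill$\square$

\paragraph{Positive definite peaks.}
We now drop the assumption on $P$. For any orientation of $D$ and any
admissible $\kappa$, we claim that
\begin{equation}\label{disconnected}
 D\cap\{Q_0+\varphi_\nu<0\}\quad\text{is disconnected for some $\nu$.}
\end{equation}
By (A), a path in $\{F>\lambda_\nu\}$ joins $x_0+\rho\nu$ either to the
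origin or to a point where $Q_0+\lambda_\nu<0$. The two alternatives define
two open sets covering the circle of directions. One of them contains a
pair $\pm\nu$, since the circle is connected. The two corresponding paths
lie in $\{F>\varphi_\nu\}$, so by \eqref{separate} they do not both end at
the origin. Hence both end in $\{Q_0+\varphi_\nu<0\}$. This set is contained
in $\{F>\varphi_\nu\}$ because $U\ge0$, and \eqref{disconnected} follows
from \eqref{separate}.

Two consequences will be used. First, \emph{the Hessian of a patch is never
positive definite}. In a patch $t=0$, so $\kappa$ may be arbitrarily small.
If $P$ were positive definite, all the polynomials $Q_0+\varphi_\nu$ would
be convex for small $\kappa$, contrary to \eqref{disconnected}.

Second, \emph{there is $\rho_*>0$ such that $P$ is not positive definite
when $|x_0|<\rho_*$}. A positive definite peak has norm at most
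$\tr P\le m$, so the Hessian of $Q_0+\varphi_\nu$ would have norm at most
$m$. As $x_0\to0$ we have $U(x_0)=O(\log(1/|x_0|))$ and
$|\nabla U(x_0)|\sim1/(2\pi|x_0|)$. Orient $D$ along
$e=\nabla U(x_0)/|\nabla U(x_0)|$. For small $|x_0|$ each $Q_0+\varphi_\nu$
then increases in the direction $e$ throughout $D$, and it is negative on
the side $x\cdot e=-R$. Its negative set in $D$ is connected, again
contrary to \eqref{disconnected}.

\paragraph{Patches near the source, proof of Theorem~\ref{thm:patches}.}
Decrease $\rho_*$ so that $U>0$ in $B_{\rho_*}(0)$, and so that the outward
flux of $\nabla U$ through each circle $|x|=\rho'\le\rho_*$ is negative.
This is possible because the flux equals $-1+O(\rho'^2)$.

Let $x$ be as in the theorem. Then $U(x)>0$, since the Hessian at a zero of
$U$ is positive semidefinite. So we may take $x_0=x$. If $|x|<\rho_*$, we
have just seen that $P$ is not positive definite. The same is true if
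$D^2U(x)$ has an eigenvalue at most $-1$, because $t<r\le1$.
Lemma~\ref{lem:local} puts $x$ in a patch.

Suppose that an annulus as in the theorem meets no patch. Then $\D U=m-1$
almost everywhere in it. So $U$ is smooth there and
$U_{11}-U_{22}-2iU_{12}$ is holomorphic. By the description of
$\partial\Gamma$ this function takes its values in a nowhere dense set, and
hence it is constant. Therefore $U$ is a quadratic polynomial on the
annulus. Its flux through a circle of radius $\rho'$ is
$(m-1)\pi\rho'^2\ge0$, a contradiction. Finally, $U$ is bounded on each
patch, so each patch is at positive distance from the origin. Finitely many
of them cannot meet all these annuli. \hfill$\square$

\section{From the odometer to the pattern}
Fix a peak $P$ and write $q_P(x)=\frac12x^TPx$.

\paragraph{Rigidity of the pattern.}
Call $v:\Z^2\to\Z$ \emph{recurrent} on a set $X$ if it is stable on $X$ and
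\[
 \max_Y(v-w)\le\max_{\partial Y}(v-w)
\]
whenever $Y\subset X$ is finite and nonempty and $w$ is stable on $Y$. The
odometer $u_n$ is recurrent on $\{u_n>0\}\setminus\{0\}$. Otherwise we could
subtract one from $u_n$ at the sites of $Y$ where $u_n-w$ is largest, and
contradict least action.

A \emph{crystal} is a function $o_P(x+y)$, with $y\in\Z^2$, plus an integer
affine function. Choose an even integer $N$ such that $NP$ has integer
entries and $N\Z^2$ consists of periods of the periodic part of $o_P$.
Every crystal can be written as
\begin{equation}\label{crystal}
 o=q_P+\ell+\pi,
\end{equation}
where $\ell$ is affine, $\pi$ is $N\Z^2$-periodic and $\min\pi=0$. Since
$o(Ne_i)-o(0)$ and $q_P(Ne_i)$ are integers, the slope of $\ell$ lies in
$\frac1N\Z^2$. The difference of two crystals is affine plus periodic. So
two crystals are equal if they agree at all sites of a closed square of side
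$N+1$ parallel to the axes.

We quote two facts from Pegden and Smart \cite[Lemmas~12 and~13]{Pattern},
which rest on the tiles constructed in \cite{LPS}. They are stated there
for $m=2$, and adding a multiple of $\frac12x_1(x_1+1)$ changes the value of
$m$. There is a norm $\|\cdot\|_P$ on $\R^2$ with the following properties.
\begin{enumerate}
\item[(1)] If $v$ is recurrent on $\Z^2$, $o$ is a crystal and $o-v$ is not
constant, then $\max_{\|x\|_P\le k}(o-v)\ge k-O(1)$ as $k\to\infty$.
\item[(2)] For every $b\in\R^2$ there is a crystal $o$ with
$|o(x)-q_P(x)-b\cdot x|\le\frac23\|x\|_P+O(1)$.
\end{enumerate}
They give the following variant of the touching lemma
\cite[Lemma~14]{Pattern}.

\begin{lemma}\label{lem:rigid}
For every $K$ there is $K'\ge K$ with the following property. Suppose that
$v$ is recurrent on $a+[-K',K']^2$, and that $f=v-q_P$ satisfies, for some
$b\in\R^2$,
\[
 f(a+z)\ge f(a)+b\cdot z-1\qquad(z\in\Z^2\cap[-K',K']^2).
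\]
Then $v$ agrees with a crystal on $a+[-K,K]^2$.
\end{lemma}

\begin{proof}
Take counterexamples with $K'\to\infty$. After translating and subtracting
integer affine functions we may assume $a=0$, $v(0)=0$ and $b\in[0,1]^2$.
The hypothesis bounds $v$ from below on each finite set. The inequality
$\D v\le m$ then bounds it from above, one neighbor at a time. Along a
subsequence $b$ converges and $v$ is eventually constant at each site. The
limit $v$ is recurrent on $\Z^2$ and satisfies $v\ge q_P+b\cdot x-1$. By (2)
some crystal has $o-v\le\frac23\|x\|_P+O(1)$, and by (1) this difference is
constant. So the limit is a crystal, which contradicts the choice of the
sequence.
\end{proof}

\paragraph{A kernel with flat faces.}
Take $K=4N+1$ in Lemma~\ref{lem:rigid} and put $\varepsilon=(K')^{-2}$. Let
$\psi:\R\to\R$ be the even convex $C^1$ function with $\psi(0)=0$ whose
derivative is the following staircase. For every $j\in\Z$ it equals $j/N$
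on an interval of length $2N$, and between consecutive intervals it
increases linearly with slope $\varepsilon$. Put
\[
 \Psi(z)=\psi(z_1)+\psi(z_2).
\]
This function grows quadratically, and $0\preceq D^2\Psi\preceq\varepsilon I$.
For $p\in\frac1N\Z^2$ the function $\Psi(z)-p\cdot z$ attains its minimum
$c_p$ exactly on a closed square $S_p$ of side $2N$. The interior of any
translate of $S_p$ contains a zero of any given function $\pi$ from
\eqref{crystal}. This will remove the periodic term without an error.

\paragraph{Why the defects are straight, proof of Theorem~\ref{thm:main}.}
Choose concentric closed disks $B\subset B_1\subset B_2\subset B_3$ in the
patch, with strictly increasing radii. We saw in Section~\ref{sec:local}
that $P$ is not positive definite, so Lemma~\ref{lem:local} applies at every
point of $B_3$. Cover $B_3$ by finitely many of the resulting open disks. On
the overlap of two of them the corresponding polynomials differ by at most
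$18\eta_n$. Their difference is affine, so it is $O(\eta_n)$ on all of
$B_3$. Since $B_3$ is connected, one polynomial is within $O(\eta_n)$ of
$U_n$ on $B_3$. In lattice units this is (a), on the larger disk
$\sqrt n\,B_3$.

Rounding the affine part of $q_n$ to an integer affine function changes it
by $O(\sqrt n)$ on this disk. Subtract the rounded function from $u_n$ and
call the result $v$. For large $n$ the function $v$ is recurrent on
$\sqrt n\,B_3$, and there
\[
 f=v-q_P=O(\sqrt n).
\]
For real $\xi\in\sqrt n\,B_2$ define the continuous function
\[
 g(\xi)=\min\bigl\{f(a)+\Psi(\xi-a):\ a\in\Z^2\cap\sqrt n\,B_3\bigr\}.
\]
Then $g=O(\sqrt n)$, and every minimizer $a$ satisfies
$|\xi-a|=O(n^{1/4})$. So for large $n$ the box $a+[-K',K']^2$ lies in
$\sqrt n\,B_3$. For sites $a+z$ of this box, minimality gives
\[
 f(a+z)-f(a)\ge\Psi(\xi-a)-\Psi(\xi-a-z)
 \ge\nabla\Psi(\xi-a)\cdot z-1 .
\]
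By Lemma~\ref{lem:rigid}, $v$ agrees with a crystal on $a+[-K,K]^2$. Write
$f=\ell+\pi$ there as in \eqref{crystal}, and let $p$ be the slope of
$\ell$. For every site $a'$ of this smaller box and every $\xi'$,
\begin{equation}\label{split}
 f(a')+\Psi(\xi'-a')
 =\ell(\xi')+\pi(a')+\bigl[\Psi(\xi'-a')-p\cdot(\xi'-a')\bigr].
\end{equation}

Take $\xi'=\xi$ and compare $a$ with $a'=a\pm Ne_i$, where $\pi$ has the
same value. The function $\psi(s)-p_is$ is strictly monotone on each side of
its minimizing interval. Hence each coordinate of $\xi-a$ is within $N$ of
the corresponding interval, and
\begin{equation}\label{inside}
 \xi-S_p\subset a+[-3N,3N]^2 .
\end{equation}
Choose a zero $a'$ of $\pi$ in the interior of $\xi-S_p$. With this choice
\eqref{split} gives $g\le\ell+c_p$ in a neighborhood of $\xi$. With $a'=a$ it
gives $g(\xi)\ge\ell(\xi)+c_p$. Thus at every point $g$ is touched locally
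from above by an affine function with slope in $\frac1N\Z^2$.

It follows that $g$ is concave. Indeed, suppose that it dips below a chord,
and take the first point of the segment where $g$ minus the chord is
smallest. The local affine majorant forces this difference to be constant
near that point, which is impossible. So each of the functions $\ell+c_p$
majorizes $g$ on all of $\sqrt n\,B_2$, and it is determined by its slope.
Since $g=O(\sqrt n)$ there, the slopes that occur for
$\xi\in\sqrt n\,B_1$ are bounded independently of $n$. They therefore lie in
a fixed finite set $\Lambda\subset\frac1N\Z^2$. On $\sqrt n\,B_1$ the
function $g$ is the minimum of at most $|\Lambda|$ affine functions. Let
$\mathcal T_n$ be the tropical curve of this minimum. It has at most
$|\Lambda|^2$ edges, each perpendicular to a difference of two elements of
$\Lambda$.

Take $C$ so large that $S_p\subset B_C(0)$ for all $p\in\Lambda$. Fix a cell
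of $\mathcal T_n$ and let $p$ be its slope. The real points $x\in\sqrt n\,B$
of this cell at distance more than $C$ from $\mathcal T_n$ form a convex
set $G$. For $x\in G$ choose $\xi\in x+S_p$. Then $\xi$ lies in the interior
of the same cell and, for large $n$, in the interior of $\sqrt n\,B_1$. So
the crystal found above for $\xi$ has slope $p$. By \eqref{inside} and the
choice $K=4N+1$, the function $v$ agrees with this crystal at all sites of
$x+[-N-1,N+1]^2$.

For nearby points $x$ these squares share a square of side $N+1$. So the
crystal is a locally constant function of $x$, and it is the same throughout
$G$. At every site of $G$ we conclude that $\sigma_n=h+\D v$ equals one
fixed translate of $h+\D o_P$. This proves (b). \hfill$\square$

\end{document}
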